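\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\poly}{\mathrm{poly}}
\title{\bf Stochastic Setup-Cost Inventory Model with Lost Sales and Lead Times:
An Efficient Approximation Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
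\textit{This paper gives an efficient polynomial-time approximation scheme for the
periodic-review inventory model with lost sales, a lead time $L$, a setup cost, and i.i.d.\
demands under the average cost criterion. For every $\eps>0$, a policy whose cost is within the
factor $1+\eps$ of the optimum over all policies is computed in time $2^{\poly(1/\eps)}$
multiplied by a fixed polynomial in $L$ and in the binary length of the other data. The policy is
obtained from an explicit formula or from a linear program whose size is bounded by a function of
$\eps$ alone, whatever the lead time, the costs, and the demand distribution are. The earlier
guarantees valid for all parameters were constant factors, even without setup costs.}
\end{abstract}

\section{Introduction}\label{sec:intro}

We consider a single-commodity periodic-review inventory system with i.i.d.\ demands, lost sales,
a deterministic lead time $L$, linear holding and shortage costs, and a setup cost $K\ge0$. The
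state of this system includes all outstanding orders, so its dynamic program grows exponentially
with $L$. We show that this growth disappears when an arbitrarily small relative error is
permitted. A policy whose average cost is at most $1+\eps$ times the optimal one can be computed
in time $2^{\poly(1/\eps)}\poly(L,N)$, where $N$ is the binary length of the costs and of the
demand distribution. No relation between the parameters is assumed.

When unmet demand is backordered, $(s,S)$ policies are optimal; see Scarf~\cite{Sca60} and
Veinott~\cite{Vei66}. Feinberg and Liang~\cite{FL17} developed the average-cost theory of that
model for quasiconvex costs and carried it over to positive lead times by Veinott's reduction to
the inventory position. They point out in \cite[Section~8]{FL17} that this reduction fails for
lost sales.

The lost-sales model with a lead time goes back to Karlin and Scarf~\cite{KS58}. For $K=0$,
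Morton~\cite{Mor69} and Zipkin~\cite{Zip08} obtained bounds on optimal orders and their
monotonicity; see also the survey by Bijvank and Vis~\cite{BV11}. Huh et al.~\cite{HJMR09} proved
that base-stock policies are asymptotically optimal for large shortage penalties. Goldberg et
al.~\cite{GKLSS16} proved the same for constant-order policies and large lead times, and Xin and
Goldberg~\cite{XG16} showed that the convergence is exponential. In these theorems $K=0$, one
parameter grows, and the rate of convergence depends on the other parameters and on the demand
distribution. In particular, they do not apply when the penalty and the lead time grow together.
Xin and Goldberg~\cite{XG16} discuss the problem of finding efficient algorithms with
arbitrarily small errors. They list algorithms combining the different regimes, as well as models
with setup costs, among the open directions.

The guarantees known for all parameter values are constant factors. Levi et al.~\cite{LJN08}
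proved the factor $2$ for dual-balancing policies when $K=0$. For the continuous-review model
with Poisson demand, Hu~\cite{Hu26} recently proved the factor $\sqrt2$ for $K=0$ and the factor
$1.932$ for $K>0$. For that model with $K=0$ and with the lead time proportional to a growing
penalty, Xin~\cite{Xin22} obtained the asymptotic factor $1.79$, and Tong and Xu~\cite{TX26}
reduced it to $1.249$. Approximation schemes were available for finite-horizon problems of fixed
dimension: Halman et al.~\cite{HKMOS09} treated a one-dimensional inventory model, and Chen et
al.~\cite{CDJ14} gave a pseudo-polynomial additive scheme for lost sales with a fixed $L$. To our
knowledge, for general demand and $L$ no polynomial-time algorithm with a factor below $2$ was
known, even for $K=0$.

The proof measures quantities in units in which the optimal cost is about $1$. Two numbers then
matter: the mean demand over a lead time and the cost of never ordering. If one of them is
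bounded, the model can be compressed to a finite one, setups included. If both are large, the
setup cost separates as an additive lot-sizing term, and the remaining problem is convex. The main
difficulty is that the penalty may be arbitrarily large, so events of small probability cannot be
neglected. For this reason, the additional losses caused by an approximation are bounded by a
small fraction of the losses of the policy being approximated.

The paper proceeds as follows. Section~\ref{sec:model} defines the model and states the main
theorem. Section~\ref{sec:plans} reduces the theorem to an additive approximation and introduces
the basic tools. Sections~\ref{sec:I} and~\ref{sec:II} treat the two bounded cases.
Section~\ref{sec:sep} separates the setup cost in the remaining case, which is solved for long
lead times in Section~\ref{sec:III} and for short ones in Section~\ref{sec:IV}. The lemmas are
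proved in the appendices.

\section{Setup-Cost Inventory Model with Lost Sales: Definitions and Main Result}\label{sec:model}

The data of the model are:
\begin{enumerate}
\item a setup cost $K\ge0$ and a unit ordering cost $\bar c\ge0$;
\item a unit holding cost $h>0$ and a penalty $p>0$ per unit of lost demand;
\item a lead time $L\in\{0,1,\ldots\}$; we put $m:=L+1$;
\item i.i.d.\ nonnegative demands $D_1,D_2,\ldots$, distributed as $D$, with mean
$\mu\in(0,\infty)$.
\end{enumerate}
Let $q_t\ge0$ be the amount delivered at the beginning of period $t$. The inventory at the end of
the period and the lost demand are
\begin{equation}\label{dyn}
I_t=(I_{t-1}+q_t-D_t)^+,\qquad \ell_t=(D_t-I_{t-1}-q_t)^+ .
\end{equation}
Let $\F_t$ be the information, including randomization, available at the end of period $t$. Thus
$D_t$ is $\F_t$-measurable, the later demands are independent of $\F_t$, and $\F_t:=\F_0$ for
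$t<0$. A \emph{policy with delay $n$} consists of an integrable $\F_0$-measurable stock $I_0\ge0$
and of $\F_{t-n}$-measurable deliveries $q_t\ge0$. Since $q_t$ is ordered at the beginning of period
$t-L$, the policies with delay $m$ are the usual randomized history-dependent policies. We call
them simply policies. The freedom to choose $I_0,q_1,\ldots,q_L$ does not affect average costs,
since from any initial state one can wait until the system is empty and then order these amounts.

For a sequence $z$ we write
\[
z(r,t]:=z_{r+1}+\dots+z_t,\qquad \av{z}:=\limsup_{T\to\infty}T^{-1}\E z(0,T],
\]
where empty sums equal $0$. The average cost and its optimal value are
\[
C(q):=\av{K\ind{q>0}+\bar cq+hI+p\ell},\qquad w:=\inf_q C(q).
\]

\begin{theorem}\label{thm:main}
Let $D$ take finitely many values. Let these values, their probabilities, and the costs be
rational numbers of total binary length $N$. There is a deterministic algorithm that, for each
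$\eps\in(0,1)$, computes in time $2^{\poly(1/\eps)}\poly(L,N)$ a policy $q$ with
\[
C(q)\le(1+\eps)w
\]
and a number $\hat w$ with $|\hat w-w|\le\eps w$. The two polynomials do not depend on the
instance. If $D$ is integer-valued, the orders can be chosen to be integer-valued.
\end{theorem}

The policy is randomized. Each order requires at most one random draw from a precomputed table
and $\poly(L,1/\eps)$ further arithmetic operations and coin tosses.

\begin{remark}
The finiteness of the support is used only to compute coefficients. For every demand distribution
with a finite mean, the proof yields a $(1+\eps)$-optimal policy from a linear program with at most
$2^{\poly(1/\eps)}$ variables and constraints or from a minimization over one variable. The
exponents below are large and have not been optimized, so the theorem concerns complexity and
does not provide a practical method.
\end{remark}

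\section{Plans and Reduction to Additive Approximation}\label{sec:plans}

This section derives Theorem~\ref{thm:main} from its additive version. Its lemmas are proved in
Appendix~\ref{apx:plans}.

If $\av I<\infty$, then $\E I_t=o(t)$, because $\E I_{t+j}\ge\E I_t-j\mu$ for all $j\ge 0$. Since
$\ell(0,t]=(D-q)(0,t]+I_t-I_0$, in this case
\begin{equation}\label{flow}
\text{$\ell$ and $\mu-q$ are interchangeable inside $\av{\cdot}$.}
\end{equation}
Hence $C(q)=\bar c\mu+\av{K\ind{q>0}+hI+(p-\bar c)\ell}$. If $p\le\bar c$, it is optimal never to
order. Otherwise, dropping the constant $\bar c\mu$ only makes relative approximation harder. So
from now on $\bar c=0$ and $h=1$. We also let $1/\eps$ be a sufficiently large integer. All
constants in $O(\cdot)$ are absolute.

\begin{assum}\label{as:norm}
$w\le1\le p\mu$.
\end{assum}

A policy $q$ and a number $g$ form an \emph{$\eps$-solution} if $C(q)\le g+O(\eps)$ and
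$g\le w+O(\eps)$.

\begin{theorem}\label{thm:add}
Under Assumption~\ref{as:norm}, an $\eps$-solution can be computed in time
$2^{\poly(1/\eps)}\poly(L,N)$.
\end{theorem}

\begin{proof}
Let $B=\eps^{-140}$. Theorem~\ref{thm:I} applies if $\mu m\le B$, and Theorem~\ref{thm:II} applies
if $\mu p\le B$. Otherwise, Theorem~\ref{thm:III} applies if $m\ge p/\eps^2$, and
Theorem~\ref{thm:IV} applies if $m<p/\eps^2$.
\end{proof}

A \emph{stationary process} is a stationary sequence $(q_t,D_t,I_t,\ell_t)_{t\in\Z}$ with a
filtration $(\F_t)_{t\in\Z}$ such that \eqref{dyn} and the above measurability and independence
conditions, with delay $m$, hold for all $t\in\Z$. Restricted to $t\ge0$, it is a policy. Such
limits are used for $K=0$ by Xin and Goldberg~\cite{XG16}. Put $Z_j:=D(0,j]-j\mu$.

\begin{lemma}\label{lm:stat}
For every policy with a finite cost there is a stationary process with no greater cost, and it
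inherits any constant upper bound on the position $I_{t-m}+q(t-m,t]$. There is also a stationary
process with cost $w$, called the stationary optimum. For it,
$\lambda:=\E q_t=\mu-\E\ell_t$ satisfies
\begin{equation}\label{basic1}
\lambda\le\E\min\{D,w+\mu\},\qquad K\lambda^2\le2\mu(w+\mu)w,
\end{equation}
and
\begin{equation}\label{basic2}
\mu\PR(q_t=0)\le w\max\{1,1/p\},\qquad \E|Z_j|\le2w\max\{1,j/p\}\quad(1\le j\le m).
\end{equation}
\end{lemma}

In intermediate steps we permit negative deliveries and voluntary losses.

\begin{definition}
Let $X_t$ be integrable i.i.d.\ real demands, adapted to $(\F_t)$ and with the later demands
independent of $\F_t$. A \emph{plan for $X$ with delay $n$} is a triple of integrable adapted
processes $(u,e,J)$ such that $u_t$ is $\F_{t-n}$-measurable and
\[
J_t=J_{t-1}+u_t-X_t+e_t,\qquad J_t\ge0,\qquad e_t\ge0 .
\]
We call $J$ the stock, $e$ the losses, $X-e$ the sales, $u^-=\max\{-u,0\}$ the returns, and
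$U_t:=J_0+u(0,t]$ the cumulative supply. The position of the plan is
$J_{t-n}+u(t-n,t]=J_t+(X-e)(t-n,t]$. It is $\F_{t-n}$-measurable.
\end{definition}

\begin{lemma}\label{lm:comp}
Consider a plan for demands $X\ge0$ and the system \eqref{dyn} with these demands.
\begin{enumerate}[(i)]
\item If a policy has $I_0=J_0$ and $Q_t:=I_0+q(0,t]\ge U_t$ for all $t$, then
$\ell(0,t]\le e(0,t]$ and $I_t\le J_t+Q_t-U_t$. Here $e$ and $J$ need not be adapted.
\item Let $J\le Y$. The policy $Q_t=\max_{0\le r\le t}U_r$ has the delay of the plan, delivers
only when $u_t>0$, and satisfies $\E I(0,T]\le\E J(0,T]+\nu_X(Y)\,\E u^-(0,T]$, where
\[
\nu_X(Y):=\E\min\{j:X(0,j]\ge Y\}\le 2Y/\E\min\{X_1,Y\}.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lm:grid}
If the demands belong to $\delta\Z$, then every plan can be replaced with a plan with values in
$\delta\Z$ and with the same delay and expectations of $J_t$, $e_t$, and $u_t^-$. Each of the
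variables is replaced with one of its roundings, up or down, to $\delta\Z$. In particular, no
setups are added.
\end{lemma}

We also use the linear program of Manne~\cite{Man60} for a control problem with finitely many
states and actions. It minimizes the expected one-step cost over the distributions of
state-action pairs that satisfy the balance equations. Every controlled process has an average cost
of at least its value, since the limit points of the expected state-action frequencies are
feasible. An optimal solution defines an initial distribution and a randomized stationary rule
that attain the value. We call this \emph{solving} the finite problem. It takes time polynomial
in the size of that problem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $K=0$ and $D$ is constant, ordering $D$ in each period costs nothing. If $D$ is not constant,
\eqref{basic2} with $j=1$ gives $w\ge2^{-\poly(N)}$. The same is true if $K>0$. Indeed, either
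$\lambda<\mu/2$ and $w\ge p\mu/2$, or \eqref{basic1} and $w\le p\mu$ give $w\ge K/(8p+8)$.

Start with $\sigma=p\mu\ge w$. Dividing $D$ and $K$ by $\sigma$ divides all costs by $\sigma$ and
ensures Assumption~\ref{as:norm}. Theorem~\ref{thm:add} then gives $g=w/\sigma+O(\eps)$. If
$g\le1/4$, then $w\le\sigma/2$, and we halve $\sigma$ and repeat. After $\poly(N)$ rounds $g>1/4$.
Then $w\ge\sigma/8$, so the error $O(\eps\sigma)$ is $O(\eps w)$. It remains to rescale $\eps$.
Integer orders are obtained from Lemma~\ref{lm:grid} with $\delta=1$ in the original units and
from Lemma~\ref{lm:comp}(i).
\end{proof}

\section{Approximation for Bounded Lead-Time Demand}\label{sec:I}

This section compresses the model when the mean demand over a lead time is bounded. The penalty
and the time between orders may be arbitrarily large. The lemmas are proved in
Appendix~\ref{apx:I}.

\begin{theorem}\label{thm:I}
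Let Assumption~\ref{as:norm} hold, and let $\mu m\le B$ for an integer $B\ge1/\eps$. Then an
$\eps$-solution can be computed in time $2^{\poly(B)}\poly(L,N)$.
\end{theorem}

We may assume that
\begin{equation}\label{nontriv}
\E\min\{D,2B\}\ge\eps\mu\qquad\text{and}\qquad K\mu\le4B^3 .
\end{equation}
Otherwise \eqref{basic1} gives $\lambda\le\eps\mu$. Then $w\ge(1-\eps)p\mu$, and never ordering is
an $\eps$-solution with $g=p\mu$. Put
\[
b=1/B,\quad Y=B^7,\quad \delta=B^{-27},\quad R=7YB/\mu,\quad
\tau=\max\{1,\lfloor m/B^{25}\rfloor\},\quad n=\lfloor m/\tau\rfloor .
\]
Since $1/\mu\le p$, we have $m\le Bp$ and $R\le7YBp$.

\begin{lemma}\label{lm:cap}
There is a stationary process with position at most $Y$ and cost at most $w+O(\eps)$.
\end{lemma}

Block $i$ consists of the periods $(i-1)\tau+1,\ldots,i\tau$, and $X_i$ is its demand. Let $n'=m$
if $\tau=1$, and let $n'=n+2$ if $\tau>1$. In the latter case $n\ge B^{25}$. In both cases
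$2n'\delta\le b$ and $(n'-1)\tau\ge m-1$. For a plan indexed by blocks define
\[
\Gamma:=\av{J+(pe+K\ind{u>0}+Ru^-)/\tau}.
\]
The sum of two plans is a plan for the sum of their demands, and $\Gamma$ is subadditive.

\begin{lemma}\label{lm:delay}
There is a plan for $X$ with delay $n'$, $J\le Y+b$, $|u|\le Y$, and $\Gamma\le w+O(\eps)$.
\end{lemma}

Round each $D_t$ at random, preserving its mean, to an adjacent multiple of $\delta/\tau$. Round
the sum over block $i$ in the same way to a multiple $\hat X_i$ of $\delta$. Such a rounding of
$z\ge0$ to a grid of mesh $\delta$ has variance at most $\delta z$. Therefore
\begin{equation}\label{round}
\E(\hat X_i-X_i)=0,\qquad|\hat X_i-X_i|\le2\delta,\qquad\E(\hat X_i-X_i)^2\le2\delta\mu\tau .
\end{equation}

\begin{lemma}\label{lm:side}
For each of the demands $\hat X-X$ and $X-\hat X$ there is an explicit plan with delay $n'$,
$J\le4b$, $|u|\le2b$, and $\Gamma=O(\eps)$.
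\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:I}]
Consider the plans for $\hat X$ with delay $n'$, values in $\delta\Z$, $J\le2Y$, and $|u|\le2Y$.
They are the controlled processes of a finite problem. Its state is
$(J_{i-1},u_i,\ldots,u_{i+n'-1},\min\{\hat X_i,4Y\})$, and its action is a pair $(J_i,u_{i+n'})$
with $J_i\ge J_{i-1}+u_i-\min\{\hat X_i,4Y\}$. Since $J$ is bounded, $e$ can be replaced with
$\mu\tau-u$ in $\Gamma$, which makes the cost a function of the state and action. There are
$(Y/\delta)^{O(n')}=2^{\poly(B)}$ state-action pairs. The law of $\min\{\hat X_i,4Y\}$ is computed
by $\tau$ truncated convolutions on a grid of $O(Y\tau/\delta)$ points. Solve this problem, and let
$g$ be its value.

Adding the plans of Lemmas~\ref{lm:delay} and~\ref{lm:side} and applying Lemma~\ref{lm:grid}, we
obtain a plan of the class considered. Hence $g\le w+O(\eps)$.

Conversely, add the plan for $X-\hat X$ to the computed plan. The sum is a plan for $X$ with
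$J\le3Y$ and $\Gamma\le g+O(\eps)$. By \eqref{nontriv}, $\tau\nu_X(3Y)\le\tau+\nu_D(3Y)\le R$. So
Lemma~\ref{lm:comp} turns the sum into a policy for the block system, with delay $n'$ and
$\av{I+(p\ell+K\ind{q>0})/\tau}\le g+O(\eps)$. Make each of its deliveries in the first period of
the corresponding block. This is a policy for the original system because $(n'-1)\tau\ge m-1$.
The setups, the losses per block, and the inventories at the ends of blocks are those of the block
system. If $\tau>1$, the inventory within block $i$ exceeds its final inventory by at most $X_i$,
and $\E X_i=\mu\tau\le B^{-24}$.
\end{proof}

\section{Approximation for Bounded Cost of Never Ordering}\label{sec:II}

This section shows that, if $\mu p$ is bounded, one can use a policy designed for a shorter lead
time after limiting its deliveries. Lemma~\ref{lm:frames} is proved in Appendix~\ref{apx:II}.

\begin{theorem}\label{thm:II}
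Let Assumption~\ref{as:norm} hold, and let $\mu p\le B$ for an integer $B\ge1/\eps$. Then an
$\eps$-solution can be computed in time $2^{\poly(B)}\poly(L,N)$.
\end{theorem}

Put $\eta=\eps/B$, so that $\eta p\mu\le\eps$, and let
\begin{gather*}
\theta=\max\{1,p\},\qquad y=(1+\mu)/\eta\le2\theta\mu/\eta,\qquad \lambda^*=\E\min\{D,y\},\\
T_1=\lceil\theta\eta^{-5}\rceil,\qquad k_0=4/\eta,\qquad T=(k_0+1)T_1,\qquad
c=T_1(\lambda^*-\eta\mu)^+ .
\end{gather*}
Divide time into \emph{frames} of $T_1$ periods, with an $\F_0$-measurable phase. A policy is
\emph{capped} if $I_0=0$ and it delivers at most $c$ in each frame. To \emph{cap} a given policy,
choose the phase uniformly and independently, run the policy virtually, and copy its deliveries
in each frame until their total reaches $c$. With $q_t=D_t=0$ for $t\le0$, define
\[
W_t:=\max_{0\le j\le T}(q-D)(t-j,t]\le I_t,\qquad \Phi(q):=\av{W+p(\mu-q)+K\ind{q>0}}.
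\]

\begin{lemma}\label{lm:frames}
The following statements hold for every delay.
\begin{enumerate}[(i)]
\item If $C(q)=O(1)$, then capping $q$ gives a policy with $\Phi\le C(q)+O(\eps)$.
\item If $q$ is capped and $\Phi(q)=O(1)$, then $C(q)\le\Phi(q)+O(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:II}]
Let $m_0=\min\{m,T\}$. If a policy has delay $T\le m$, then the deliveries entering $W_t$ are
independent of the demands entering $W_t$. So postponing all deliveries by $m-T$ periods gives a
policy with delay $m$ and the same value of $\Phi$. By Lemma~\ref{lm:frames}(ii), it suffices to
find $g\le w+O(\eps)$ and a capped policy with delay $m_0$ and $\Phi\le g+O(\eps)$.

Let $p\ge1$. Then $\mu m_0\le\mu T=\poly(B)$, and the optimal cost for the delay $m_0$ is at most
$w$. Apply Theorem~\ref{thm:I} with this delay, and cap the resulting policy.

Let $p<1$. Then $T=\poly(B)$. Put $\delta=\eta\mu/(T+1)$ and
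$\hat D_t=\min\{\delta\lfloor D_t/\delta\rfloor,2T\mu\}$. Define $\hat W\ge W$ and
$\hat\Phi\ge\Phi$ with $\hat D$ in place of $D$. Minimizing $\hat\Phi$ over the capped policies
with delay $m_0$ and deliveries in $\delta\Z$ is a finite problem of size $2^{\poly(B)}$. Its state
consists of the place in the frame, the outstanding orders, and the last $T$ deliveries and rounded
demands. Solve it, and let $g$ be its value.

To bound $g$, cap the stationary optimum and replace each delivery $q_t$ with
$\hat q_t=\delta\lfloor(q_t-T\delta)^+/\delta\rfloor$. This raises $p(\mu-q_t)$ by at most
$p\eta\mu\le\eps$. Consider an interval of at most $T$ periods on which $\hat q-\hat D$ has a
positive sum. It contains a positive $\hat q_t$. It contains no demand above $2T\mu$, because its
deliveries total at most $(k_0+2)c\le2T\mu$. So rounding has lowered its deliveries by at least
$T\delta$ and its demands by at most $T\delta$. Hence the new $\hat W_t$ does not exceed the old
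$W_t$, and $g\le w+O(\eps)$ by Lemma~\ref{lm:frames}(i).
\end{proof}

\section{Separation of Setup Costs for Fast-Moving Items}\label{sec:sep}

This section and the next two deal with the following case. The lemmas stated here are proved in
Appendix~\ref{apx:sep}.

\begin{assum}\label{as:fast}
$w\le1$ and $\mu\min\{m,p\}\ge\eps^{-140}$.
\end{assum}

Let $\kappa:=\min_{k=1,2,\ldots}\{K/k+\mu(k-1)/2\}$ be the optimal deterministic lot-sizing cost,
and let $k^*$ attain the minimum. From now on the block length is
\[
\tau=1\ \text{ if }\min\{m,p\}<\eps^{-16},\qquad
\tau=\lfloor\eps^8\min\{m,p\}\rfloor\ \text{ otherwise}.
\]
Under Assumption~\ref{as:fast}, $\mu\tau\ge\eps^{-124}$, and either $\tau=1$ or $\tau\ge\eps^{-8}$.

For the stationary optimum define $G$ by $G_0=0$ and $G_t-G_{t-1}=q_t-\mu$. The \emph{trough} of
block $i$ is its first period at which $G$ attains its minimum $\underline G_i$ over the block. Let
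$H\ge0$ be the expectation of the average of $G_t-\underline G_i$ over block $i$. Thus $H$ is the
inventory caused by the unevenness of deliveries within blocks.

\begin{theorem}\label{thm:saw}
Under Assumption~\ref{as:fast}, the stationary optimum satisfies
$H+K\PR(q_t>0)\ge\kappa-O(\eps)$.
\end{theorem}

\begin{proof}
Since $\lambda\ge\mu-1/p\ge\mu/2$, \eqref{basic1} gives $K\le8(1+1/\mu)$. If $\tau=1$, then
$\kappa\le K\le16$, and $\PR(q_t=0)=O(\eps)$ by \eqref{basic2}. Let $\tau>1$. Cut a block before
each of its deliveries. Within a piece, $G$ decreases by $\mu$ per period. So, on a piece of
length $k$, the sum of $G_t-\underline G_i$ is at least $\mu k(k-1)/2\ge\kappa k-K$. The number of
pieces exceeds the number of deliveries by at most one. Thus $H+K\PR(q_t>0)\ge\kappa-K/\tau$, and
$K/\tau=O(\eps)$.
\end{proof}

The matching upper bound comes from batching orders, a device also used by Hu~\cite{Hu26}.

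\begin{lemma}\label{lm:batch}
A policy with delay $m+k^*-1$ can be converted into a policy with delay $m$ and cost at most
$\av{I+p\ell}+\kappa$, where $I$ and $\ell$ refer to the former policy.
\end{lemma}

The next lemma allows us to observe the system only once per block. Its second part is a version
of Ottaviani's inequality with a relative error.

\begin{lemma}\label{lm:ott}
Let Assumption~\ref{as:fast} hold, $\tau>1$, and $\eta:=12\eps^3$.
\begin{enumerate}[(i)]
\item $\E\max_{j\le\tau}|Z_j|=O(\eps^4)$, and $\PR(|Z_j|>\eps)\le\eta$ for $j\le2\tau$.
\item For each $j$ in a finite set of nonnegative integers, fix a real $a_j$ and an integer
$j^*\in[j,j+2\tau]$. Let $\Xi=\max_j(a_j+Z_j)$ and $\Xi^*=\max_j(a_j+Z_{j^*})$. Then, for all real $z$,
\[
\E(\Xi-\eps-\max\{z,\Xi^*\})^+\le2\eta\,\E(\Xi^*-z)^+ .
\]
The same holds with $-Z$ in place of $Z$.
\end{enumerate}
\end{lemma}

\section{Fast-Moving Items: Long Lead Times}\label{sec:III}

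This section shows that, for long lead times, a constant order with a delayed correction is nearly
optimal.

\begin{theorem}\label{thm:III}
Let Assumption~\ref{as:fast} hold and $m\ge p/\eps^2$. Then an $\eps$-solution can be computed in
time $\poly(L,N,1/\eps)$.
\end{theorem}

Extend the demands to $t\le0$ by simulation. For $r\in[0,\mu]$ define
\[
W^k_t=\max_{0\le j\le k}\big(jr-D(t-j,t]\big),\qquad
\rho^k_s=\Big(\min_{1\le i\le k}\big(ir-D(s,s+i]\big)\Big)^+\in[0,r],
\]
and let $\psi_k(r)=\E W_t^k$ and $F(r)=p(\mu-r)+\psi_m(r)$. If $r$ is delivered in every period
and the newest stock is sold first, then $\rho_s^k$ is the part of the delivery in period $s+1$
that remains after $k$ demands. The next theorem and its corollary need neither
Assumption~\ref{as:norm} nor Assumption~\ref{as:fast}.

\begin{theorem}\label{thm:lifo}
For integers $1\le A\le m\le n$, the policy $I_0=0$, $q_t=r-\rho^A_{t-n-A}$ has delay $n$, and
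\[
\av{I+p\ell}\le\Big(1+\frac pA+\frac{n-m+A-1}{m}\Big)F(r).
\]
\end{theorem}

\begin{proof}
The definitions give $W_t^k-W_t^{k-1}=\rho^k_{t-k}$. Since $\rho^k_s$ is nonincreasing in $k$, the
sequence $\psi_k(r)$ is concave in $k$. It is also nondecreasing, and $\psi_0=0$. For $k=n+A-1$,
\[
W_t^k=(W^k_{t-1}-\rho^k_{t-n-A}+r-D_t)^+\ge(W^k_{t-1}+q_t-D_t)^+ .
\]
By induction $I_t\le W_t^k$, and so $\av I\le\psi_k\le k\psi_m/m$. In addition,
$\E q_t=r-(\psi_A-\psi_{A-1})\ge r-\psi_m/A$. Now use \eqref{flow}.
\end{proof}

For the stationary optimum, $I_t\ge\max_{j\le m}(q-D)(t-j,t]$, and the deliveries in this maximum
are independent of the demands in it. As in Xin and Goldberg~\cite{XG16}, Jensen's inequality gives
\begin{equation}\label{jensen}
\E I_t\ge\psi_m(\lambda).
\end{equation}
Taking $n=m$, $A=\lceil\sqrt{pm}\rceil$, and a minimizer $r$ of $F$, we obtain the following.

\begin{corollary}
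Let $K=0$ and $p\le L+1$. For every demand distribution, this policy costs at most
$\big(1+2\sqrt{p/(L+1)}\big)w$.
\end{corollary}

\begin{example}
Constant-order policies admit no such bound. Let $p\ge1$ and $\PR(D=0)=\gamma=1-\PR(D=1)$. The
base-stock policy with level $m$ loses nothing and costs $m\gamma$. For a constant order $r=\mu-x$
with $x>0$, squaring \eqref{dyn} in the steady state gives
$2x\E I=\E(r-D)^2-\E\ell^2\ge\gamma r^2-(x+\gamma)x$. So its cost $px+\E I$ is at least
$\max\{x,r\sqrt\gamma-\gamma/2\}$. For every $L$, the ratio of the best constant-order cost to $w$
is therefore unbounded as $\gamma\downarrow0$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:III}]
We first show that
\begin{equation}\label{lbIII}
F(\lambda)+\kappa\le w+O(\eps).
\end{equation}
For $\tau=1$ this follows from \eqref{jensen} and Theorem~\ref{thm:saw}, since $H=0$. Let $\tau>1$,
and fix $t$. For $0\le j\le m-2\tau$, let $t-j^*$ be the trough of the block preceding the one that
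contains $t-j$, and put $a_j=G_t-G_{t-j^*}$. Then $j<j^*<j+2\tau$, and $a_j$ and $j^*$ are
$\F_{t-m}$-measurable. The walk $Z'_j=D(t-j,t]-j\mu$, $j\le m$, is independent of $\F_{t-m}$, and
$I_t\ge a_j-Z'_{j^*}$. Lemma~\ref{lm:ott}(ii) with $z=0$, applied conditionally on $\F_{t-m}$, gives
\[
\E\max_j(a_j-Z_j')\le\eps+(1+2\eta)\E I_t .
\]
The increments of $G$ have mean $\lambda-\mu\in[-1/p,0]$, so $\E a_j\ge H-(\mu-\lambda)(j+2\tau)$.
By Jensen's inequality, the left-hand side is at least $H+\psi_{m-2\tau}(\lambda)-2\tau/p$. Since
$\tau\le\eps^8\min\{m,p\}$ and $\psi_k$ is concave in $k$, we get
$H+\psi_m(\lambda)\le\E I_t+O(\eps)$. Theorem~\ref{thm:saw} yields \eqref{lbIII}.

The function $\psi_m$ is nondecreasing in $r$. So one of the rates $r=\mu-i\eps/p$,
$i=0,\ldots,1/\eps$, satisfies $F(r)\le F(\lambda)+\eps$. The number $\psi_m(r)$ is the mean of the
recursion $W\mapsto(W+r-D)^+$ after $m$ steps from $0$. Put $\gamma=\eps/m$, and round the result of
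each step up to the set $\{0\}\cup\{\gamma(1+\gamma)^k:k\ge0\}$. The law of the rounded recursion
is computable in polynomial time. Its mean errors satisfy
$0\le d_j\le(1+\gamma)d_{j-1}+\gamma(1+\psi_j)$, and so $d_m=O(\eps)(1+\psi_m)$. Let $r$ minimize
the resulting upper estimate $\hat F$ of $F$ over the above rates, and put $g=\hat F(r)+\kappa$.
By \eqref{lbIII}, $g\le w+O(\eps)$.

In particular, $\kappa=O(1)$ and $k^*-1\le2\kappa/\mu=O(\eps m)$. Theorem~\ref{thm:lifo} with
$n=m+k^*-1$ and $A=\lceil p/\eps\rceil<\eps m+1$, followed by Lemma~\ref{lm:batch}, gives a policy
with cost at most $g+O(\eps)$.
\end{proof}

\section{Fast-Moving Items: Short Lead Times}\label{sec:IV}

This section treats the last case, which includes a lead time and a penalty growing together. The
lemmas are proved in Appendix~\ref{apx:IV}.

\begin{theorem}\label{thm:IV}
Let Assumption~\ref{as:fast} hold and $m<p/\eps^2$. Then an $\eps$-solution can be computed in time
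$2^{\poly(1/\eps)}\poly(L,N)$.
\end{theorem}

Let $n=m$ if $\tau=1$, and let $n=\lfloor m/\tau\rfloor+3$ if $\tau>1$. Put $\bar p=p/\tau$,
$M=\eps^{-41}$, $\delta=\eps/n$, and $T=n/\eps$. Then
\begin{equation}\label{parIV}
n=O(\eps^{-18}),\qquad \bar p+n=O(\eps^{-2}\bar p),\qquad T^2M^2/(\mu\tau)=O(\eps).
\end{equation}
Let $d_t=D_t-\mu$, and let $\xi_i$ be the sum of $d_t$ over block $i$.

\begin{lemma}\label{lm:block}
There is a stationary plan for $\xi$ with delay $n$ that is a function of $(\xi_i)_{i\in\Z}$ and
satisfies $e_i=(\xi_i-J_{i-1}-u_i)^+$ and $\E J_i+\bar p\,\E e_i\le w-\kappa+O(\eps)$.
\end{lemma}

Next we make the demand finitely valued. Write $[z]=\max\{-M,\min\{z,M\}\}$. Let $\hat d_t$ be
$[d_t]$ rounded up to a multiple of $\delta/\tau$, and let $\hat\xi_i$ be the sum of $\hat d_t$
over block $i$. Let $\zeta_i$ be $[\hat\xi_i]$ rounded up to a multiple of $\delta$. Define
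\[
f_i=(\hat\xi_i-M)^++\sum_{t\in\text{block }i}(d_t-M)^+,\qquad r_i=\zeta_i+f_i-\xi_i\ge0,\qquad
\beta=\bar p\,\E f_i+n\,\E r_i .
\]
The policy will give up the demand $f_i$ and hold the surplus $r_i$ for $n$ blocks. The cost
$\beta$ of doing so need not be small, but the next lemma shows that it is unavoidable.

\begin{lemma}\label{lm:trunc}
There is a stationary plan for $\zeta$ with delay $n$ and
$\E J_i+\bar p\,\E e_i+\beta\le w-\kappa+O(\eps)$.
\end{lemma}

\begin{lemma}\label{lm:impl}
Let a plan for $\xi$ have delay $n$, cost $v:=\av{J+\bar pe}=O(1)$, and $u_i\ge-4TM-r_{i-n}$, where
$r_i:=0$ for $i\le0$. It can be explicitly converted into a policy with delay $m+\tau-1$ and
$\av{I+p\ell}\le v+O(\eps)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:IV}]
The law of $\hat\xi_i$ is computed by $\tau$ convolutions on a grid of $O(\tau^2M/\delta)$ points.
This gives $\beta$ and the law of $\zeta_i$. Consider the following linear program. Its variables
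are the values of the functions $U_i(\zeta_1,\ldots,\zeta_{i-n})$ and
$V_i(\zeta_1,\ldots,\zeta_i)$, $1\le i\le T$, which represent cumulative supply and sales, and $V_0=0$:
\begin{align*}
\text{minimize}\quad&\frac1T\,\E\Big[\sum_{i=1}^T(U_i-V_i)+n(U_T-V_T)+\bar p\big(\zeta(0,T]-V_T\big)\Big]\\
\text{subject to}\quad&-iM\le V_i\le U_i\le iM,\qquad V_i\le V_{i-1}+\zeta_i .
\end{align*}
Its size is $(M/\delta)^{O(T)}=2^{\poly(1/\eps)}$. Let $g_0$ be its value, and put
$g=g_0+\beta+\kappa$.

For the plan of Lemma~\ref{lm:trunc}, take the conditional expectations of $J_0+u(0,i]$ and
$(\zeta-e)(0,i]$ given $\zeta_1,\ldots,\zeta_T$. These functions $U_i$ and $V_i$ have the required
arguments, and they satisfy $V_i\le U_i$, $V_i\le V_{i-1}+\zeta_i$, and hence $V_i\le iM$. Project
both onto $[-iM,iM]$. The constraints then hold, since $\zeta_i\ge-M$. The projection does not
increase $U_i-V_i$ and does not decrease $V_T$. So $g_0\le(1+\eps)(\E J_i+\bar p\,\E e_i)$, and
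$g\le w+O(\eps)$.

Now use an optimal solution in consecutive episodes of $T$ blocks. In block $i$ of an episode,
deliver $U_i-U_{i-1}$, where $U_0=0$, and lose $\zeta_i-(V_i-V_{i-1})+f_i$. Return the surplus
$r_i$ exactly $n$ blocks later. Return the final stock $U_T-V_T\le2TM$ exactly $n$ blocks after the
end of the episode. This is a plan for $\xi$ with delay $n$, cost at most $g_0+\beta$, and
$u_i\ge-4TM-r_{i-n}$. Since $\kappa\le g=O(1)$, we have $k^*-1\le2\kappa/\mu<\tau$. So
Lemmas~\ref{lm:impl} and~\ref{lm:batch} give a policy with cost at most $g+O(\eps)$.
\end{proof}

\appendix

\section{Proofs to Section~\ref{sec:plans}}\label{apx:plans}

\begin{proof}[Proof of Lemma~\ref{lm:stat}]
Shift the trajectory of the policy by an independent time uniform on $\{1,\ldots,T\}$, setting the
variables with nonpositive original indices to zero. As $T\to\infty$, the resulting laws are tight
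in the product topology, because $\av I<\infty$, $q_t\le I_t+D_t$, and $\ell_t\le D_t$. Every limit
point is stationary. Equations \eqref{dyn}, a bound on the position, and the independence of the
future demands from $\F_t:=\sigma(q_{r+m},D_r,I_r,\ell_r:r\le t)$ pass to the limit. The cost does
not increase, being nonnegative and lower semicontinuous. The same argument, for policies with costs
tending to $w$ and for sufficiently long horizons, gives the stationary optimum.

Let $A_t=I_{t-1}+q_t$. It is independent of $D_t$, and $\E A_t\le w+\mu$. Since
$\lambda=\E\min\{D_t,A_t\}$, Jensen's inequality gives the first inequality in \eqref{basic1}. Next,
$I_t^2-I_{t-1}^2\ge q_t^2-2A_tD_t$. The variables $\min\{I_t^2,k\}-\min\{I_{t-1}^2,k\}$ have mean
zero and are at least $-2A_tD_t$. Letting $k\to\infty$, Fatou's lemma gives
$\E q_t^2\le2\mu(w+\mu)$. Combine this with $\lambda^2\le\PR(q_t>0)\E q_t^2$ and $K\PR(q_t>0)\le w$.

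If $q_t=0$, then $D_t\le I_{t-1}+\ell_t$, which gives the first inequality in \eqref{basic2}. For
$j\le m$, the variable $y=I_{t-j}+q(t-j,t]$ is independent of $D(t-j,t]$, and
$y-D(t-j,t]=I_t-\ell(t-j,t]$. So $\E|\E y-D(0,j]|\le w\max\{1,j/p\}$. Replacing $\E y$ with $j\mu$
at most doubles the left-hand side.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:comp}]
(i) We have $\ell(0,t]=\max_{r\le t}(X(0,r]-Q_r)^+$ and $X(0,r]-Q_r\le e(0,r]-J_r\le e(0,t]$. Also
$I_t=Q_t-X(0,t]+\ell(0,t]$.

(ii) Let $t'\le t$ be the last time with $Q_{t'}=U_{t'}$. Then $I_{t'}\le J_{t'}\le Y$, nothing is
delivered in $(t',t]$, and $Q_t-U_t\le u^-(t',t]$. If $I_t>0$, then $X(t',t]<Y$. Hence
\[
I_t\le J_t+\sum_{r=1}^tu_r^-\ind{X(r,t]<Y}.
\]
Here $u_r$ is independent of $X(r,t]$, and $\sum_{j\ge0}\PR(X(0,j]<Y)=\nu_X(Y)$. The bound on
$\nu_X(Y)$ follows from Wald's identity for the demands truncated at $Y$.
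\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:grid}]
Let $\varphi(z)=\delta\lfloor z/\delta+\omega\rfloor$, where $\omega$ is independent, uniform on
$[0,1)$, and known at time $0$. Apply $\varphi$ to the cumulative supply $U_t$ and to the cumulative
sales $V_t=(X-e)(0,t]$. For all $z,z'$, the difference $\varphi(z)-\varphi(z')$ is a rounding of
$z-z'$ to $\delta\Z$ with mean $z-z'$. The lemma follows, since $J_t=U_t-V_t$, $u_t=U_t-U_{t-1}$, and
$e_t=X_t-(V_t-V_{t-1})$.
\end{proof}

\section{Proofs to Section~\ref{sec:I}}\label{apx:I}

We use the following construction twice.

\begin{lemma}\label{lm:ration}
For $t\in\Z$, let $s_t\in[0,X_t]$ be $\F_t$-measurable, and let $P_t\ge0$ be bounded and
$\F_{t-k}$-measurable. Suppose that $a_t:=P_t-P_{t-1}+s_{t-k}\ge0$. Put
$x_t=\min\{s_t,(s(t-k,t]-P_t)^+\}$. Then
\[
u_t=a_t-x_{t-k},\qquad e_t=X_t-s_t+x_t,\qquad J_t=P_t-(s-x)(t-k,t]
\]
form a plan with delay $k$ and position $P$.
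\end{lemma}

\begin{proof}
Only $J_t\ge0$ needs a proof. It is clear if $x=s$ on $(t-k,t]$. Otherwise let $r$ be the last index
in this interval with $x_r<s_r$. Then $x_r\ge s(r-k,r]-P_r$, and so
\[
(s-x)(t-k,t]\le s(t-k,r]-x_r\le P_r-s(r-k,t-k]=P_t-a(r,t]\le P_t .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:cap}]
Let $s=D-\ell$ be the sales and $\Pi$ be the position of the stationary optimum. Then
$\E\Pi_t\le1+\mu m\le2B$. With $\Delta=B^4$, put
\[
C_t=Y-\big(s(0,t-m]\bmod\Delta\big),\qquad P_t=\min\{\Pi_t,C_t\}.
\]
The increments of $\Pi$ and $C$ at time $t$ are at least $-s_{t-m}$, so Lemma~\ref{lm:ration}
applies with $k=m$. For $t>m$, $a_t>0$ only if $q_t>0$ or if the cumulative sales reach a new multiple
of $\Delta$. So the additional setups cost at most $K\mu/\Delta\le4/B$ per period.

If $x_t>0$, then $P_t<s(t-m,t]\le\Pi_t$. Hence $P_t=C_t>Y-\Delta\ge Y/2$, and both events
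\begin{equation}\label{two}
\{\Pi_t>Y/2\}\qquad\text{and}\qquad\{D(t-m,t]>Y/2\}
\end{equation}
occur. The first event has probability at most $4B/Y$ and is independent of the demands in
$(t-m,t]$. Write $S=D(t-m,t]$. Since $\ell(t-m,t]\ge(S-\Pi_t)^+$ and $\E\Pi_t\le Y/4$, Jensen's
inequality gives $\E(S-Y/4)^+\le m/p$. As $x_t\le D_t$, exchangeability implies
\[
\E x_t\le\frac{4B}{Ym}\,\E[S;S>Y/2]\le\frac{8B}{Ym}\,\E(S-Y/4)^+\le\frac{8B}{Yp}.
\]
Since $J_t\le I_t+x(t-m,t]$ and $m\le Bp$, the additional holding and penalty costs are at most
$(m+p)\sup_t\E x_t=O(1/B)$.

The returns need a sharper estimate. Let $S'=D(t-m,t-1]$. If $x_t>0$, then
$s_t-x_t\ge P_t-S'\ge Y-\Delta-S'$. Since $u_{t+m}=P_{t+m}-P_{t+m-1}+s_t-x_t$ and $0\le P\le Y$,
\[
u^-_{t+m}\le\min\{D_t,\Delta+S'\}\ind{x_t>0}.
\]
On the second event in \eqref{two}, either $D_t>Y/4$ or $S'>Y/4$. By independence and Markov's
inequality,
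\[
\E u^-_{t+m}\le\frac{4B}Y\Big((\Delta+B)\frac{4\mu}Y+\mu\frac{4B}Y\Big)=O(B^5\mu/Y^2).
\]
Apply Lemma~\ref{lm:comp}(ii). As $\nu_D(Y)\le R$, this adds $O(B^6/Y)=O(1/B)$ to the cost.

For the resulting policy, $Q_t=U_r$ for some $r\le t$, and its cumulative sales are at least those of
the plan. So its position at time $t\ge m$ is at most $P_r\le Y$. Lemma~\ref{lm:stat} completes the
proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:delay}]
Take the process of Lemma~\ref{lm:cap}. Let $u_i$, $e_i$, and $s_i$ be its deliveries, losses, and
sales in block $i$, and let $J_i=I_{i\tau}$. We index the filtration by blocks. This is a stationary
plan for $X$ with delay $n$, $u\ge0$, position $\Pi_i\le Y$, and $\Gamma\le w+O(\eps)$. This proves
the lemma if $\tau=1$.

Let $\tau>1$. Apply Lemma~\ref{lm:ration} with $k=n+2$ and $P_i=\Pi_{i-2}+b$. Then $a_i=u_{i-2}$,
so no setups are added, and the new plan has the stated bounds. Moreover,
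\[
x_i\le(s(i-2,i]-J_{i-2}-b)^+\le u(i-2,i].
\]
Put $y=J_{i-n}+u(i-n,i-2]\le Y$, $S=X(i-n,i]$, and $\Lambda_i=e(i-n,i-2]$. Since
$J_{i-2}=y-s(i-n,i-2]\ge0$, we have $\Lambda_i\ge X(i-n,i-2]-y$, and $x_i>0$ implies that
$X(i-2,i]>b$ and $S>y+b$.

Condition on $\F_{i-n}$ and $S$. The $n$ demands forming $S$ remain exchangeable. So, on the event
$\{S>y+b\}$,
\[
\PR(x_i>0\mid\F_{i-n},S)\le\frac{2S}{nb},\qquad
\E[\Lambda_i\mid\F_{i-n},S]\ge\Big(1-\frac2n\Big)S-y\ge\Big(\frac b{Y+b}-\frac2n\Big)S\ge\frac{bS}{4Y}.
\]
The variable $u(i-2,i]$ is $\F_{i-n}$-measurable. Using also stationarity and $u(0,n-1]\le Y$,
we obtain
\[
\E x_i\le\frac{8Y}{nb^2}\,\E\big[u(i-2,i]\,\Lambda_i\big]
=\frac{8Y}{nb^2}\,\E\Big[e_0\sum_{j=2}^{n-1}u(j-2,j]\Big]\le\frac{16Y^2}{nb^2}\,\E e_0 .
\]
The new plan increases $\Gamma$ by at most $b+(n+2+(p+R)/\tau)\E x_i$. The factor in parentheses is
$O(YBp/\tau)$, and $\E e_0=O(\tau/p)$. So the increase is $b+O(Y^3B^3/n)=O(1/B)$.
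\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:side}]
Let $\Sigma_i$ be the partial sums of the demand under consideration, with
$\Sigma_i=\bar\Sigma_i=0$ for $i\le0$. Put $\bar\Sigma_i=\Sigma_i$ if
$|\Sigma_i-\bar\Sigma_{i-1}|\ge b$, and $\bar\Sigma_i=\bar\Sigma_{i-1}$ otherwise. Define
\[
u_i=\bar\Sigma_{i-n'}-\bar\Sigma_{i-n'-1},\qquad e_i=0,\qquad J_i=2b+\bar\Sigma_{i-n'}-\Sigma_i .
\]
By \eqref{round} and $2n'\delta\le b$, we have $0\le J\le4b$ and $|u|\le2b$. The jumps of
$\bar\Sigma$ are increments of the martingale $\Sigma$ between successive stopping times. By their
orthogonality, the expected number of jumps in the first $i$ blocks is at most $2\delta\mu\tau i/b^2$.
Thus $\Gamma\le4b+(K+2bR)\,2\delta\mu/b^2=O(1/B)$ by \eqref{nontriv}.
\end{proof}

\section{Proofs to Section~\ref{sec:II}}\label{apx:II}

\begin{proof}[Proof of Lemma~\ref{lm:frames}]
(i) By \eqref{flow}, $\Phi(q)\le C(q)$. Capping increases neither $W$ nor the number of setups. So it
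suffices to show that it removes deliveries at an average rate of $O(\eta\mu)$. The deliveries of $q$
in a frame do not exceed the final inventory plus the sales in the frame. The sales in period $t$
are at most $\min\{D_t,y\}+D_t\ind{I_{t-1}+q_t>y}$. The sum of $\min\{D_t,y\}$ over a frame has mean
at most $c+T_1\eta\mu$ and variance at most $T_1y\mu$. Since the phase is uniform, the rate of
removal is at most
\[
\av I/T_1+\eta\mu+\sqrt{y\mu/T_1}+\mu(\av I+\mu)/y .
\]
This is $O(\eta\mu)$, because $1/T_1\le\eta^5/p\le\eta^5\mu$ and $y\mu/T_1\le2\eta^4\mu^2$.

(ii) We may assume that $c>0$. Since $c\le T_1\mu$, we have $\av W\le\Phi(q)=O(1)$. Fix $t$ and the
phase, and let $t_0>t_1>\cdots$ be the ends of frames before $t$. Put
\[
N_k=\max_{t_k\le r\le t}(q-D)(r,t],\qquad
M_k=\max_{t_{k+1}\le r\le t_k}(q-D)(r,t_k]\le\min\{c,W_{t_k}\}.
\]
Then $I_t=\lim_kN_k$, $N_{k_0}\le W_t$, and $N_{k+1}=\max\{N_k,M_k+(q-D)(t_k,t]\}$. So
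$N_{k+1}-N_k\le M_k$, and this difference vanishes unless $D(t_k,t_0]<(k+2)c$. Thus
\[
I_t\le W_t+\sum_{k\ge k_0,\ t_k>0}M_k\ind{D(t_k,t_0]<(k+2)c}.
\]
For $k\ge k_0$ we have $(k+2)c\le kT_1(\lambda^*-\eta\mu/2)$. A sum of independent nonnegative
variables, whose second moments total $v$, falls below its mean by $x$ with probability at most
$\exp(-x^2/(2v))$. This is the Chernoff bound based on $\exp(-z)\le1-z+z^2/2$, $z\ge0$. Applied to the
variables $\min\{D_r,y\}$, it shows that the $k$th indicator has mean at most
\[
\exp\big(-kT_1\eta^2\mu/(8y)\big)\le\exp\big(-k/(16\eta^2)\big).
\]
Given the phase, this indicator is independent of $M_k$. The time average of $\E M_k$ is at most
$\min\{c,T_1\av W\}=O(\eta^{-6})$, where the first term is used if $p\ge1$ and the second if $p<1$.
Hence $\av{I-W}=O(\eps)$, and \eqref{flow} completes the proof.
\end{proof}

\section{Proofs to Section~\ref{sec:sep}}\label{apx:sep}

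\begin{proof}[Proof of Lemma~\ref{lm:batch}]
Divide time into groups of $k^*$ periods with an independent uniform phase. Run the given policy
virtually, and make all its deliveries of each group in the first period of the group. The delay is
then $m$, and the setups cost at most $K/k^*$ per period. Each unit arrives $(k^*-1)/2$ periods
earlier on average, and $\av q\le\mu$ by \eqref{flow}. Apply Lemma~\ref{lm:comp}(i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:ott}]
(i) We use two standard consequences of symmetrization; see Ledoux and Talagrand~\cite{LT91}. For
independent centered variables $\xi_1,\ldots,\xi_k$, Khintchine's inequality gives
$\E|\sum\xi_i|\ge8^{-1/2}\E(\sum\xi_i^2)^{1/2}\ge(8k)^{-1/2}\sum\E|\xi_i|$. L\'evy's inequality gives
$\E\max_{j\le\tau}|Z_j|\le4\E|Z_\tau|$. For $k=\eps^{-8}$ we have $k\tau\le\min\{m,p\}$, so
$\E|Z_{k\tau}|\le2$ by \eqref{basic2}. Hence $\E|Z_\tau|\le6\eps^4$. Since $\E|Z_j|$ is nondecreasing
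in $j$, it is at most $12\eps^4$ for $j\le2\tau$. Now use Markov's inequality.

(ii) Fix $y$, and stop at the first $j$ with $a_j+Z_j>y+\eps$. By (i), with conditional probability
at least $1-\eta$ we then have $a_j+Z_{j^*}>y$. Therefore
\[
\PR(\Xi>y+\eps,\ \Xi^*\le y)\le\eta\,\PR(\Xi>y+\eps)\le\frac\eta{1-\eta}\,\PR(\Xi^*>y).
\]
Integrate over $y\ge z$.
\end{proof}

\section{Proofs to Section~\ref{sec:IV}}\label{apx:IV}

\begin{proof}[Proof of Lemma~\ref{lm:block}]
Until the last step we do not require $e$ and $J$ to be adapted.

\emph{Step 1: removing the lot-sizing cost.} If $\tau=1$, take $(q-\mu,\ell,I)$ from the stationary
optimum, and put $k=m$. Let $\tau>1$, and put $k=\lfloor m/\tau\rfloor-1$. Let $\Lambda_i$ be the loss
in block $i+1$, and define
\[
z_i=G_{i\tau}-\underline G_{i+1}-I_{i\tau},\qquad x_i=(z_i-\eps-\Lambda_i)^+ .
\]
The variable $z_i$ and the trough $t$ of block $i+1$ are $\F_{i\tau}$-measurable. Since $I_t\ge0$, we
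have $\Lambda_i\ge z_i+d(i\tau,t]$. By Lemma~\ref{lm:ott}(i), $\Lambda_i\ge(z_i-\eps)^+$ with
conditional probability at least $1-\eta$. Hence
$\E x_i\le\eta\E(z_i-\eps)^+\le2\eta\E\Lambda_i=2\eta\tau\E\ell_t$. Put
\[
u_i=\underline G_{i+1}-\underline G_i-x_{i-k-1},\qquad e_i=\Lambda_i+x_i,\qquad
J_i=\eps+\Lambda_i-z_i+x(i-k-1,i]\ge0 .
\]
The identity $I_{i\tau}-I_{(i-1)\tau}=G_{i\tau}-G_{(i-1)\tau}-\xi_i+\Lambda_{i-1}$ shows that
$J_i=J_{i-1}+u_i-\xi_i+e_i$. The variable $u_i$ is $\F_{(i-k)\tau}$-measurable, because
$(k+1)\tau\le m$. The increments of $G$ have a nonpositive mean, so $-\E z_i\le\E I_t-H$. Therefore
\[
\E J_i\le\E I_t-H+\eps+\tau/p+2\eta m/p=\E I_t-H+O(\eps),\qquad \bar p\,\E e_i\le(1+2\eta)p\,\E\ell_t .
\]
For both $\tau=1$ and $\tau>1$, Theorem~\ref{thm:saw} gives
$\E J_i+\bar p\,\E e_i\le w-\kappa+O(\eps)$. Replace all variables with their conditional
expectations given $(\xi_j)_{j\in\Z}$. The linear constraints and the means are preserved, and $u_i$
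becomes a fixed function of $(\xi_{i-k},\xi_{i-k-1},\ldots)$.

\emph{Step 2: increasing the delay from $k$ to $n$.} Consider $n$ copies of the plan, indexed by the
residues $a$ modulo $n$. Copy $a$ is active in block $i$ if $(i-a)\bmod n<k$. It applies the plan to
the i.i.d.\ sequence of the demands in its active blocks. In the other blocks it has no deliveries,
demands, or losses, and it keeps its stock. Exactly $k$ copies are active in each block. So the sum of
the copies divided by $k$ satisfies the balance equation for $\xi$. It is stationary, since a time
shift permutes the copies. Going back $k$ active blocks means going back $n$ blocks, so its delay is
$n$. The mean loss is unchanged, and the mean stock is multiplied by $n/k=1+O(\eps)$.

\emph{Step 3: making the plan adapted.} Replace $J_i$ with $\sup_{j\ge0}(u-\xi)(i-j,i]$, which is not
larger, and then replace $e_i$ with $(\xi_i-J_{i-1}-u_i)^+$. The result is an adapted stationary
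plan. The mean loss equals $-\E u_i$ before and after this change.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:trunc}]
We use Harris's inequality~\cite{Har60}: if $\phi$ is an integrable nondecreasing function of
independent real variables and $\mathcal A$ is a decreasing event, then
$\E[\phi;\mathcal A]\le\PR(\mathcal A)\,\E\phi$.

Let $\pi=\PR(\max_{j\le\tau}|Z_j|>M/4)$. Doob's inequality and \eqref{basic2} give
$\pi=O(\eps^{-2}/M)=O(\eps^{39})$. Call block $i$ \emph{low} if $\hat\xi_i<-M$ or if $d_t<-M$ for one
of its periods. This is a decreasing event of probability at most $\pi$. If the block is not low,
then $r_i\le2\delta$. Let $(u,e,J)$ be the plan of Lemma~\ref{lm:block}.

\emph{Step 1: the plan already loses almost all of $f$.} The variable $A_i=J_{i-1}+u_i$ is independent
of the demands in block $i$, and $\E A_i^+\le\E(A_i-\xi_i)^+=\E J_i=O(1)$. If $f_i>e_i$, then
$\zeta_i-r_i=\xi_i-f_i<A_i$. So $A_i>M/2$, or the block is low, or $\hat\xi_i<3M/4$. The integral of
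$f_i$ over the first event is $O(1/M)\E f_i$ by independence. Over the second event it is at most
$\pi\E f_i$ by Harris's inequality. On the third event $f_i=\sum_t(d_t-M)^+$, and $d_t>M$ forces the
sum of $\hat d$ over the other periods of the block to be below $-M/4$. The latter event is
independent of $d_t$ and has probability at most $\pi$. So the third integral is at most
$\pi\E f_i$ as well. Thus $\E(f_i-e_i)^+=O(\eps^{39})\E f_i$. It follows that $\E f_i\le2\E e_i$, and that
$e_i':=(e_i-f_i)^+$ satisfies
\begin{equation}\label{ef}
\E e_i'+\E f_i=\E e_i+\E(f_i-e_i)^+\le(1+O(\eps^{39}))\,\E e_i .
\end{equation}

\emph{Step 2: the plan does not rely on low blocks.} Its position $P_i=J_i+(\xi-e)(i-n,i]$ is
independent of the demands in the blocks $(i-n,i]$, and $P_i\ge(\zeta-r-e')(i-n,i]$. Put
\[
\phi_i=(\zeta(i-n,i]-P_i-2n\delta)^+,\qquad
x_i=\phi_i\ind{\text{one of the blocks $(i-n,i]$ is low}}.
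\]
Then $\phi_i\le x_i+e'(i-n,i]$. Harris's inequality, applied conditionally on $P_i$, gives
$\E x_i\le n\pi\E\phi_i\le n\pi(\E x_i+n\E e_i)$. By \eqref{parIV},
\begin{equation}\label{ex}
\E x_i\le2n^2\pi\,\E e_i=O(\eps^3)\,\E e_i .
\end{equation}

\emph{Step 3: the new plan.} Define
\[
\tilde e=e'+x,\qquad \tilde u_i=P_i-P_{i-1}+(\zeta-\tilde e)_{i-n},\qquad
\tilde J_i=P_i+2n\delta-(\zeta-\tilde e)(i-n,i]\ge0 .
\]
This is a stationary plan for $\zeta$ with delay $n$. We have $\E P_i=\E J_i-n\E e_i$ and
$\beta=(\bar p+n)\E f_i+n\E\zeta_i$. Hence
\[
\E\tilde J_i+\bar p\,\E\tilde e_i+\beta
=\E J_i+\bar p\,\E e_i+2\eps+(\bar p+n)(\E\tilde e_i+\E f_i-\E e_i).
\]
By \eqref{parIV}, $(\bar p+n)\E e_i=O(\eps^{-2})$. So the last term is $O(\eps)$ by \eqref{ef} and
\eqref{ex}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:impl}]
Let $Z_{i,j}$ be the sum of $d_t$ over the first $j$ periods of block $i$, and let
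$A_i=J_{i-1}+u_i$. For $i\ge1$ put
\[
x_i=\Big(\max_{1\le j\le\tau}Z_{i,j}-\eps-\max\{A_i,\xi_i\}\Big)^+
\le\bar x_i:=\max_{1\le j\le\tau}Z_{i,j}-\xi_i\le\mu\tau,
\]
and let $x_i=\bar x_i=0$ for $i\le0$. If $\tau=1$, then $x_i=0$. If $\tau>1$,
Lemma~\ref{lm:ott}(ii) with $a_j=0$, $j^*=\tau$, and $z=A_i$ gives
$\E x_i\le2\eta\E(\xi_i-A_i)^+\le2\eta\E e_i$.

Start with the stock $J_0+\eps$. Deliver $\mu$ in every period, and deliver $u_i-x_{i-n}$ in addition
in the first period of block $i$. The delay is $(n-1)\tau+1\ge m+\tau-1$. Charge the loss $e_i+x_i$
in the first period of block $i$. The stock after $j$ periods of this block is
\[
\eps+x(i-n,i]+A_i+e_i-Z_{i,j}.
\]
It is nonnegative because $A_i+e_i\ge\max\{A_i,\xi_i\}$, and its mean is
$\eps+\E x(i-n,i]+\E J_i$. We have obtained a plan for $D$, with nonadapted losses and stock, whose
holding and penalty costs are at most $v+\eps+2\eta(\bar p+n)\av e=v+O(\eps)$.

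Let $U_t$ be its cumulative supply, and use the policy $Q_t=\max_{r\le t}U_r$. By
Lemma~\ref{lm:comp}(i), it remains to show that $\av{Q-U}=O(\eps)$. The gap $Q-U$ is at most the
content of a queue that is served at rate $\mu$ per period and receives
$a_i=4TM+r_{i-n}+\bar x_{i-n}$ at the beginning of block $i$. The variables $a_i$, $i>n$, are i.i.d.,
and $\E r_i\le\beta/n=O(1/n)$ by Lemma~\ref{lm:trunc}.

Let $\tau=1$. Then $\bar x_i=0$ and $r_i\le\mu$, because $d_t\ge-\mu$. The increment $a_i-\mu$ of the
queue is therefore at most $4TM$. It is at most $-4TM$ unless $r_{i-n}>\mu/2$, which has probability
$O(1/\mu)$. A comparison with a reflected simple random walk gives $\av{Q-U}=O(TM/\mu)=O(\eps)$.

Let $\tau>1$. Then $n\ge\eps^{-8}$, so $\E(r_i+\bar x_i)=O(\eps)$ by Lemma~\ref{lm:ott}(i). Also
\[
r_i\le2\delta+(-M-\hat\xi_i)^++\sum_t(-M-d_t)^+\le3\mu\tau .
\]
By \eqref{parIV}, $\E a_i\le\mu\tau/2$ and $\E a_i^2=O(\eps\mu\tau)$. The content $\Omega_i$ carried
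into block $i$ satisfies $\Omega_{i+1}=(\Omega_i+a_i-\mu\tau)^+$ and $\Omega_1=0$. Kingman's
bound~\cite{Kin62} for this recursion gives
\[
\E\Omega_i\le\frac{\E a_{n+1}^2}{2(\mu\tau-\E a_{n+1})}=O(\eps).
\]
After $j$ periods of the block, the content is at most $\Omega_i+(a_i-j\mu)^+$. The average of this
over $j$ is at most $\Omega_i+a_i^2/(2\mu\tau)$, whose mean is $O(\eps)$.
\end{proof}

\end{document}
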